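\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,geometry,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{conv}{Convention}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\sa}{\mathsf{a}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\Is}{I^\sharp}
\newcommand{\cpb}{\overline{\mathbb{CP}}{}^2}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Mod}{Mod}

\begin{document}

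\title{Maslov gradings and triple cup products in instanton Floer homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove two structural results for framed instanton homology over $\C$. First, for every closed oriented $3$-manifold $Y$, the actions of $H_1(Y)$ and $H_2(Y)$ on $\Is(Y)$ satisfy a universal relation involving the triple cup product. In particular, the triple cup product annihilates the summand that corresponds to the torsion spin$^c$ structures. Second, the framed instanton homologies of rational homology spheres admit absolute $\Q$-gradings for which the components of cobordism maps obey the degree formula of Heegaard Floer theory. Both results are obtained by transporting one of Mu\~noz's relations from a surface to a Heegaard splitting and then to a $4$-manifold. No comparison with another Floer theory is used.
\end{abstract}
\maketitle

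\tableofcontents

\section{Introduction}

The framed instanton homology $\Is(Y)$ of a closed oriented $3$-manifold was defined by Kronheimer-Mrowka \cite{KM11b}. Its generators come from $SU(2)$-representations of $\pi_1(Y)$, which is the source of most of its applications. Kronheimer-Mrowka \cite[Conjecture 7.24]{KM10} proposed that, over $\C$, it agrees with the Heegaard Floer group $\widehat{HF}(Y)$. This has led to a search for instanton counterparts of the structures of Heegaard Floer theory, and several have been found.
\begin{enumerate}[(1)]
\item Scaduto \cite{Sca15} developed Floer's exact triangle and a link surgery spectral sequence for $\Is$, and computed its Euler characteristic.
\item Baldwin-Sivek \cite{BS23} split the map of a cobordism $W$ with $b_1(W)=0$ into components $\Is(W,\nu;s)$. The class $s$ plays the role of the first Chern class of a spin$^c$ structure.
\item Li-Ye \cite{LY22a,LY22b} proved integral and rational surgery formulae, and used them to match the two dimensions for many families of $3$-manifolds.
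\end{enumerate}

The Maslov grading is missing from this list. Ozsv\'ath-Szab\'o \cite[Theorem 7.1]{OS06} gave $\widehat{HF}$ an absolute $\Q$-grading in torsion spin$^c$ structures, for which cobordism maps have degree $(c_1^2-2\chi-3\sigma)/4$. The index of the anti-self-duality operator only gives $\Is$ a $\Z/4$-grading, and its integer lifts, as in \cite{FS92}, depend on a range of Chern-Simons values. Li-Ye \cite{LY22b} point out that for this reason thinness of knots has no direct instanton definition. They also note that few computations are available when $b_1(Y)>0$. Their own computations in that case rest on the action of $H_1(Y)$.

In this paper, we find a relation that this action satisfies for every $3$-manifold, and we construct a Maslov grading for rational homology spheres. The two results are the $3$- and $4$-dimensional consequences of a single relation on a surface. The following outline contains the statements.

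\medskip

{\bf Section \ref{sec: prelim}}. We set up relative Donaldson invariants on the chain level, allowing the insertion of chains with boundary. We then extract the relation we need from Mu\~noz's presentation \cite{Mun99} of the instanton homology of a surface times a circle.

\medskip

{\bf Section \ref{sec: descent}}. On the chain level, a relation comes with a null-homotopy. We use Johnson's computation of the abelianization of the Torelli group to choose a null-homotopy that is invariant under the mapping class group. It is then compatible with every handlebody bounded by the surface. The secondary obstruction is an invariant $1$-cochain on a graph of handlebodies, and we classify such cochains.

\medskip

{\bf Section \ref{sec: cup}}. We apply this to a Heegaard splitting. For a multicurve $\lambda\subset Y$, let $\Is(Y,\lambda)$ be the framed instanton homology with the bundle dual to $\lambda$. Let $\Is(Y,\lambda;0)$ be the summand on which $\mu(S)$ is nilpotent for every $S\in H_2(Y)$. Let $\tau_Y\in\Lambda^3H_1(Y)$ be the triple cup product form, with the sign fixed in Section \ref{subsec: conv}.

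\begin{thm}\label{thm: cup}
Suppose $Y$ is a closed, connected, oriented $3$-manifold and $\lambda\subset Y$ is a multicurve. Let $\{\psi_i\}$ and $\{S_i\}$ be dual bases of $H_1(Y;\C)$ and $H_2(Y;\C)$. Then we have the following.
\begin{enumerate}[(1)]
\item On $\Is(Y,\lambda)$, we have
$$\sum_i\mu(\psi_i)\mu(S_i)=\frac{9}{32}\,\mu(\tau_Y).$$
\item On $\Is(Y,\lambda;0)$, we have $\mu(\tau_Y)=0$.
\end{enumerate}
\end{thm}

\begin{rem}
When $b_1(Y)=1$, part (1) says that $H_1(Y)$ acts trivially away from $\Is(Y,\lambda;0)$. We know of no published counterpart of part (2) in Heegaard Floer theory. It is a necessary condition for an isomorphism between the two theories that respects the $H_1(Y)$-actions and the torsion summands.
\end{rem}

{\bf Sections \ref{sec: total} and \ref{sec: components}}. We apply the same construction to a cobordism. Section \ref{sec: total} gives a commutator formula for the total cobordism map, and Section \ref{sec: components} separates the components.

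\begin{thm}\label{thm: grading}
There are gradings
$$\Is(Y)=\bigoplus_{r\in\Q}\Is_r(Y),$$
defined for all rational homology spheres $Y$, with the following properties.
\begin{enumerate}[(1)]
\item $\Is(S^3)$ lies in grading $0$.
\item Suppose $W:Y\to Y'$ is a cobordism between rational homology spheres with $b_1(W)=0$, and $\nu\in H_2(W;\Z)$. Then every component $\Is(W,\nu;s)$ is homogeneous of degree
$$d(W,s)=\frac{s^2-2\chi(W)-3\sigma(W)}{4}.$$
\end{enumerate}
\end{thm}

\begin{rem}
Applied to mapping cylinders, part (2) shows that the gradings are preserved by diffeomorphisms. Between integer homology spheres the degrees are integers, so rounding down gives $\Z$-gradings with the same properties on that subcategory. Theorem \ref{thm: grading} is an existence statement. We do not prove that the gradings are unique or that they agree with those on $\widehat{HF}$, and we do not construct a grading when $b_1(Y)>0$.
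\end{rem}

\begin{rem}
Several ideas come from earlier work. Integrating a function of $\mu(\mathrm{pt})$ over chains is Witten's descent procedure \cite{Wit88}. The constants $1,-\frac1{32},\frac3{1024}$ below are the first Taylor coefficients of the Seiberg-Witten period in the work of Moore-Witten \cite{MW97}. This suggested the statements, but is not used in the proofs. Our decompositions of $4$-manifolds are variants of the trisections of Gay-Kirby \cite{GK16} and of the loops in curve complexes studied by Islambouli-Klug \cite{IK21}. Homotopy-coherent $\mu$-operators also appear in the work of Tang-Ye \cite{TY26}.
\end{rem}

\section{Preliminaries on relative invariants}\label{sec: prelim}

\subsection{Conventions}\label{subsec: conv}

Manifolds are smooth, compact and oriented. Coefficients are in $\C$ unless stated otherwise. A \textbf{bundle} is an $SO(3)$-bundle that lifts to $U(2)$, and we use gauge transformations of determinant one. On a $4$-manifold, bundles are considered up to adding instantons, so isomorphisms need only be defined away from finitely many interior points. A closed surface is \textbf{odd} if $w_2$ is nonzero on it. A connected closed $3$-manifold $N$ is \textbf{admissible} if it contains an odd surface. In that case $I(N)$ denotes its $\Z/8$-graded instanton homology.

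Let $x$ be the class of a point. Following \cite{BS23}, we take $\Is(Y,\lambda)$ to be the $2$-eigenspace of $\mu(x)$ on $I(Y\# T^3)$, with a nontrivial bundle on $T^3$. A cobordism $W$ is connected and has a base path. Summing with $T^3\times I$ along the path gives a cobordism $W^\#$, which defines the maps on $\Is$.

\begin{thm}[{\cite[Theorem 1.16 and the discussion after it]{BS23}}]\label{thm: BS}
Suppose $(W,\nu)$ is a cobordism with $b_1(W)=0$. Its map with $e^h$ inserted, for $h\in H_2(W)$, is a finite sum
$$e^{h\cdot h/2}\sum_s e^{s(h)}\,\Is(W,\nu;s)$$
over characteristic homomorphisms $s:H_2(W;\Z)\to\Z$. Moreover, we have the following.
\begin{enumerate}[(1)]
\item If $W$ contains a connected surface $S$ of genus $g\ge1$ with $S\cdot S>2g-2$, then all components vanish.
\item For a composition along a rational homology sphere, the component for $s$ is the composition of the components for its two restrictions.
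\item On $W\#\cpb$, with exceptional sphere $e$, only classes with $s(e)=\pm1$ contribute. The components are $\frac12\Is(W,\nu;s|_W)$ for the bundle $\nu$, and $\frac12s(e)\Is(W,\nu;s|_W)$ for the bundle $\nu+e$.
\item For $h\in H_2(W;\Z)$, we have $\Is(W,\nu+h;s)=(-1)^{(s(h)+h\cdot h)/2+\nu\cdot h}\Is(W,\nu;s)$.
\end{enumerate}
\end{thm}

For a space $K$ with basepoint $*$, let $C(K)=\C\,{*}\oplus\widetilde C(K)$ be the singular chain complex. Let
$$\Delta_k:C(K)\to\Sym^kC(K)$$
be the iterated Alexander-Whitney diagonal, with values in the graded symmetric power. Projecting each factor to $\widetilde C(K)$ gives the \textbf{reduced diagonal} $\ell_k$. Both are natural chain maps, and only $\ell_k$ depends on the basepoint. On chains of positive dimension, $\ell_1$ is the identity and
\begin{equation}\label{eq: diagonals}
\Delta_k=\sum_{j=1}^k\binom kj *^{k-j}\ell_j .
\end{equation}
For a closed $3$-manifold we have $\ell_2[Y]=2\sum_i\psi_iS_i$. We fix the sign of $\tau_Y$ by
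\begin{equation}\label{eq: tau}
6\tau_Y=\ell_3[Y]=\sum_i\psi_i\,\ell_2[S_i].
\end{equation}
The second equality is coassociativity. Inserting a product $c_1\cdots c_k$ means evaluating the slant product of $\mathbf u\times\dots\times\mathbf u$ with $c_1\times\dots\times c_k$, where $\mathbf u$ is $-\frac14p_1$ of the universal bundle. This fixes the signs for odd classes.

\subsection{Relative invariants on the chain level}

\begin{defn}
A \textbf{piece} is a connected $4$-manifold with a bundle, all of whose boundary components are admissible. At most one component is called \textbf{free}, and the others are called \textbf{ends}. A non-identity morphism $U\to U'$ is an embedding, covered by a bundle isomorphism, where $U$ has a free boundary that is sent to the interior of $U'$, and ends are sent to ends.
\end{defn}

For a piece $U$, add to $C(U)$ one $4$-dimensional generator $\varepsilon_N$ for each end $N$, whose boundary is a fundamental cycle of $N$. Let $\cS(U)$ be the graded symmetric algebra on the resulting complex, where an $i$-chain has degree $4-i$. Let $\bA(U)$ be its cohomology. A piece $Z$ without free boundary has a fundamental class $[Z]\in\bA(Z)$ of degree $0$.

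\begin{prop}\label{prop: foundation}
Consider a countable category of pieces in which composable strings of non-identity morphisms have bounded length. Suppose that each closed piece is simply connected, has a bundle with $w_2\ne0$, and has $b^+$ larger than this bound. Then there is a functor $\cF$ to $\Z/8$-graded cochain complexes and a natural chain map $\Phi:\cS\to\cF$ with the following properties.
\begin{enumerate}[(1)]
\item $H\cF(U)$ is the tensor product of the groups $I(N)$ over the components $N$ of $\partial U$. Morphisms induce cobordism maps. On products of classes of dimension at most two, $\Phi$ induces the relative Donaldson invariant.
\item If $Z$ has no free boundary and $y\in\bA(Z)$ is a product of classes of dimension at most two, then in cohomology
$$\Phi([Z]\,y)=\Big(\frac{\deg y}{8}+\frac3{16}\big(\chi(Z)+\sigma(Z)\big)\Big)\Phi(y).$$
\end{enumerate}
\end{prop}

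\begin{proof}
We combine families of broken metrics, as in \cite[Section 3.9]{KM11a}, with the usual cutting down of moduli spaces, as in \cite[Section 2]{KM95}.

{\bf Step 1}. We choose the families. Give each piece a metric with cylindrical ends and a regular holonomy perturbation, using the same data on ends that are identified by a morphism. In the Floer complex of $\partial U$, grade a generator $a$ by the dimension of the moduli spaces on $U$ with limit $a$, and orient it by their determinant line. With this convention no homology orientations are needed.

For a string $U_0\to\dots\to U_n$, choose by induction on $n$ a regular family of data on $U_n$ over $[0,\infty]^n$. The coordinate $T_i$, for $0\le i<n$, stretches the free boundary of $U_i$. The face $T_i=0$ is the family for the string with $U_i$ omitted. The face $T_i=\infty$ is the product of the family on $U_i$ with a family on $U_n\setminus U_i$. The latter families are chosen in the same way. There are no reducibles, by admissibility or by the assumption on closed pieces. Counting isolated solutions on the cobordisms defines an $A_\infty$-functor.

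{\bf Step 2}. We cut down by chains. Choose subfunctors $C^1,C^2,\dots$ of the chain functor, each quasi-isomorphic to it and spanned by countably many smooth simplices in the interiors. Build them by adding generic simplices one at a time, so that simplices with different superscripts are in general position. For each $j$, choose also a countable dense set of generic loops based at the vertices of $C^j$, closed under the morphisms.

For each string and each simplex $c$ of $C^j(U_0)$, choose two sections of the complexified adjoint bundle $\fg_\C$ over the product of the parametrized moduli spaces with $c$. We take rapidly convergent sums of traceless parts of holonomies around the loops of index $j$, transported within $c$. The coefficients are functions on the product of $c$ with the cube, and they vanish near the faces where the loop meets a broken neck. These holonomies span the fibre at an irreducible connection. Hence the sections can be chosen inductively, compatibly with the faces of $c$ and of the cube, so that all the conditions below are transverse. The locus where the two sections are dependent is dual to $c_2(\fg_\C)=4\mathbf u$.

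For $c_1\otimes\dots\otimes c_k\in C^1\otimes\dots\otimes C^k$, count with weight $4^{-k}$ the solutions together with points of $c_1,\dots,c_k$ at which the corresponding pairs are dependent. Suppose a sequence in such a space of dimension at most one loses $l\ge1$ instantons. The $j$-th condition persists in the limit unless a bubble point lies on $c_j$ or on a loop of index $j$. Dropping that condition raises the dimension by $4-\dim c_j$. By general position, one bubble point accounts for at most $4$ if it lies only on simplices, and for at most $4+1$ if it lies on a loop. The limit therefore lies in a transversely cut out space of dimension at most $1-8l+5l<0$. So there is no bubbling. The boundary points come from faces of the simplices, faces of the cube, and Floer trajectories. Thus the counts form an $A_\infty$-natural transformation.

{\bf Step 3}. We treat the generators $\varepsilon_N$. In $C^j$ we use a representative $\varepsilon$ whose boundary is a generic cycle in a collar of $N$. Fix two independent sections of $\fg_\C$ over each critical point $a$ on each end. By the index theorem, there are numbers $r(a)$ such that a moduli space on a piece without free boundary has dimension
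\begin{equation}\label{eq: index}
8\kappa+\sum_a r(a)-\frac32(\chi+\sigma).
\end{equation}
Here the sum is over the limits, and $\kappa$ is $-\frac14p_1$ relative to the fixed sections.

A factor $\varepsilon$ imposes no condition. Instead, it weights a solution by $\kappa_\varepsilon+r(a)/8$. Here $\kappa_\varepsilon$ is $-\frac14p_1$ of the region beyond $\partial\varepsilon$, relative to the sections on $\partial\varepsilon$ and at the limit $a$. Along a one-dimensional space, this weight jumps exactly where the condition for $\partial\varepsilon$ is met. It drops by $1/8$ when a trajectory of index one breaks off at $N$. To cancel the drop, split the Floer complex of $N$ into its homology and two-term acyclic summands. This gives a grading operator $\mathsf n$ that is zero on the homology and for which the differential has degree $-1$. Add $\mathsf n/8$ to the weight. The identities of Step 2 then continue to hold.

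The total weight of $[Z]$ is $\kappa+\frac18\sum r(a)+\frac18\sum\mathsf n$. The last term acts as zero on cohomology, so (\ref{eq: index}) gives part (2).

{\bf Step 4}. The bar construction replaces the $A_\infty$-functor and transformation by strict ones, at the cost of resolving the source. We also have the natural maps $\Sym^kC\to C^{\otimes k}\leftarrow C^1\otimes\dots\otimes C^k$, where the second is a quasi-isomorphism. Taking homotopy pushouts along these quasi-isomorphisms gives $\cF$ and $\Phi$. Part (1) holds by construction.
\end{proof}

\begin{conv}
Each argument below uses countably many pieces and diffeomorphisms, which can be listed before $\cF$ is chosen. A diffeomorphism between diagrams of pieces is regarded as an embedding into a copy of the target enlarged by collars. The enlargement induces quasi-isomorphisms on $\cS$ and $\cF$, and we omit it from the notation. A bounded number of successive enlargements suffices.
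\end{conv}

\begin{lem}\label{lem: handles}
If $U'$ is obtained from $U$ by attaching $k$ one-handles to the free boundary, then the inclusion and the action of the new loops give an isomorphism $H\cF(U)\otimes\Lambda^*\C^k\cong H\cF(U')$.
\end{lem}

\begin{proof}
We may assume $k=1$. Let $\psi$ be the new loop. The exact triangle for an unknot shows that the dimension at most doubles. The one-handle map followed by the dual three-handle map is zero, and it becomes a nonzero multiple of the identity when $\psi$ is inserted (\textit{cf.} \cite[Theorem 7.16]{Don02}). Since $\mu(\psi)^2=0$, the stated map is injective.
\end{proof}

\subsection{Relations on a surface}

Suppose $S$ is an odd surface of genus $n\ge1$. Write
$$\alpha=[S],\qquad\gamma=\ell_2[S],\qquad v=x-2 .$$
The class $\gamma\in\Lambda^2H_1(S)$ is a nonzero multiple of the symplectic class. Let $J_n\subset\bA(S\times D^2)$ be the kernel of $\Phi$. It is a $\Z/8$-graded ideal, and it annihilates $I(N)$ whenever $S\subset N$.

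\begin{lem}\label{lem: Munoz}
We have the following.
\begin{enumerate}[(1)]
\item The map $\Phi:\bA(S\times D^2)\to I(S\times S^1)$ is onto. For $n=1$, it kills $\alpha$ and $H_1(S)$, and the quotient is $\cA=\C[x]/(x^2-4)$.
\item For every $n_0$ there is a polynomial $\rho(x,\alpha,\gamma)$ of degree $2$ mod $8$ that lies in $J_n$ for all $n\le n_0$ and satisfies
\begin{equation}\label{eq: rho}
\rho\equiv\alpha-\frac{\gamma}{32}+\frac{7v\gamma}{1024}\pmod{(v^2)+(\alpha,\gamma)^2}.
\end{equation}
\item For $n\ge5$, the ideal $J_n$ is killed by the ring homomorphism
$$\fq:\bA(S\times D^2)\to\Lambda^*H_1(S)/\Lambda^{\ge4}H_1(S),\qquad x\mapsto2,\quad\alpha\mapsto\gamma/32,$$
which is the identity on $H_1(S)$.
\end{enumerate}
\end{lem}

\begin{proof}
Mu\~noz \cite{Mun99} uses the variables $a=2\alpha$, $\beta=-4x$ and $\gamma$. Set $\zeta_0=1$ and
$$\zeta_{r+1}=a\zeta_r+r^2(\beta+(-1)^r8)\zeta_{r-1}+2r(r-1)\gamma\zeta_{r-2}.$$
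He proves that the $\Z/4$-graded Floer homology is the quotient of $\bA$ by the ideal
$$J^+=\sum_k\Lambda_0^kH_1(S)\cdot(\zeta_{n-k},\zeta_{n-k+1},\zeta_{n-k+2}),$$
where $\Lambda^k_0$ is the primitive part. He also proves that the eigenvalues satisfy $|a|=4j$ and $\beta=(-1)^j8$ for some $0\le j<n$.

This group is one eigenspace of an involution of degree $4$ on $I(S\times S^1)$ (\textit{cf.} \cite[Section 7]{KM10}). The other eigenspace is therefore the quotient by $J^-=\vartheta(J^+)$, where $\vartheta$ multiplies elements of degree $m$ by $e^{2\pi im/8}$. The map $\vartheta$ preserves $|a|$ and changes the sign of $\beta$, so $J^+$ and $J^-$ are coprime. Hence $\Phi$ is onto and $J_n=J^+\cap J^-$. This gives part (1).

Put $b=\beta-8$ and work modulo $(b^2)+(a,\gamma)^2$. The recursion gives
\begin{gather*}
\zeta_2\equiv b,\qquad\zeta_3\equiv(64+5b)a+4\gamma,\qquad\zeta_5\equiv16(b+16)\zeta_3+24b\gamma,\\
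\zeta_{2m}\equiv0\quad(m\ge2),\qquad\zeta_{2m+1}\equiv4m^2(b+16)\zeta_{2m-1}\quad(m\ge3).
\end{gather*}
So for $m\ge2$, the element $\zeta_{2m+1}$ is a unit times $a+\frac1{16}(1-\frac7{128}b)\gamma$. Applying $\vartheta$ turns $b$ into $4v$, and turns this expression into a multiple of the right side of (\ref{eq: rho}).

Take $2m+1\ge n_0$. By the Chinese remainder theorem, some multiple of $\vartheta\zeta_{2m+1}$ lies in $J_n$ for all $n\le n_0$, satisfies (\ref{eq: rho}), and vanishes to high order at $(x,\alpha,\gamma)=(-2,0,0)$. Twice its component of degree $2$ mod $8$ is the required $\rho$. This gives part (2). The same formulae show that $\fq(\vartheta\zeta_r)=0$ for all $r\ge2$, so $\fq(J^-)=0$. This gives part (3).
\end{proof}

\begin{rem}\label{rem: T3}
For a nontrivial bundle on $T^3$, the groups $H_1(T^3)$ and $H_2(T^3)$ are spanned by classes carried by odd tori. By part (1), they act as zero on $I(Y\# T^3)$, and $\mu(x)^2=4$ there.
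\end{rem}

\section{Descent to handlebodies}\label{sec: descent}

Fix $G\ge5$, and take $\rho$ from Lemma \ref{lem: Munoz} with $n_0=G+2$. Define
$$\tilde\rho(x,\ell_1,\ell_2,\ell_3)=\rho(x,\ell_1,\ell_2)+\frac3{1024}\ell_3 .$$
The class $\ell_3[S]$ of a surface is zero, so the added term only matters on the chain level.

\subsection{Primitives and the Torelli group}

Suppose $S$ is an odd surface of genus $n\le n_0$. A \textbf{primitive} on $S$ is a triple $(*,\sa,\xi)$, where $*$ is a point of $S\times D^2$, the cycle $\sa$ represents $[S]$, and $\xi\in\cF(S\times D^2)$ has degree $1$ and satisfies
$$d\xi=\Phi\tilde\rho(*,\ell_1\sa,\ell_2\sa,\ell_3\sa).$$
Primitives exist by Lemma \ref{lem: Munoz}.

If even cycles $z_i$ are changed by boundaries $\partial c_i$, then a polynomial $p(z)$ changes by the boundary of
\begin{equation}\label{eq: homology}
\int_0^1\sum_ic_i\,(\partial_ip)(z+t\,\partial c)\,dt .
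\end{equation}
Any two polynomial formulae for such a homology differ by a boundary, because the free differential algebra on the $z_i$ and $c_i$ has no odd cohomology. For the same reason, these homologies are additive under successive changes. Adding cycles $c_i'$ to the $c_i$ changes (\ref{eq: homology}) by a cycle in the class $\sum[c_i'](\partial_ip)([z])$.

By (\ref{eq: diagonals}), we can regard $\tilde\rho$ as a polynomial in $*,\Delta_1\sa,\Delta_2\sa,\Delta_3\sa$. Given two primitives, choose a path between the basepoints and a $3$-chain between the cycles. Then $\xi'-\xi$, corrected by $\Phi$ of (\ref{eq: homology}), is a cycle. We call its class in $I(S\times S^1)$ the \textbf{difference} of the primitives.

\begin{lem}\label{lem: path}
The difference is independent of the $3$-chain. If $n\ge5$, its image under $\fq$ lies in $\Lambda^3H_1(S)$ and is independent of the path.
\end{lem}

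\begin{proof}
The first statement holds because $H_3(S)=0$. The map $\fq$ preserves degrees mod $4$, so the image lies in $\Lambda^3$. By (\ref{eq: diagonals}), the derivative in $*$ with the $\Delta_k$ fixed is $\partial_x-2\ell_1\partial_{\ell_2}-3\ell_2\partial_{\ell_3}$. So adding a loop $\psi$ to the path changes the difference by $\pm\psi$ times
$$\partial_x\rho-2\alpha\,\partial_\gamma\rho-\frac9{1024}\gamma .$$
By (\ref{eq: rho}), the map $\fq$ sends this to $(7+2-9)\gamma/1024=0$.
\end{proof}

Suppose $\phi$ is an automorphism of $S$ and its bundle that acts trivially on $H_1(S)$. Let $\kappa_S(\phi)\in\Lambda^3H_1(S)$ be $\fq$ of the difference between a primitive and its image under $\phi$. Since differences are additive, $\kappa_S(\phi)$ is independent of the primitive, and $\kappa_S$ is a homomorphism that is equivariant under conjugation.

\begin{lem}\label{lem: Torelli}
If $5\le n<n_0$, then $\kappa_S=0$.
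\end{lem}

\begin{proof}
The gauge group of $S$ has finitely many components. Its identity component is generated by maps to a circle subgroup with support in a disk, and each of these is conjugate to its inverse. So $\kappa_S$ vanishes on the gauge group. The identity component of $\mathrm{Diff}(S)$ is perfect \cite{Thu74}. Hence $\kappa_S$ descends to the Torelli group $\mathcal I_n$ of the closed surface.

Johnson \cite{Joh80,Joh85} proved that $H_1(\mathcal I_n;\C)$ is the irreducible representation $\Lambda^3_0H_1(S)$. A genus-one bounding pair map $\phi$ is sent to the primitive part of $c\wedge a\wedge b$. Here $c$ is the class of the two curves, and $a,b$ are dual curves in the subsurface between them. Thus
$$\kappa_S(\phi)=f_n\;c\wedge\Big(a\wedge b-\frac{\omega}{n-1}\Big)$$
for a constant $f_n$, where $\omega$ is the symplectic class.

Add a trivial handle to $S$ inside $S\times D^2$, away from the support of $\phi$. This gives a surface $S'$ of genus $n+1$ and an embedding $S'\times D^2\to S\times D^2$ that commutes with $\phi$. The embedding takes primitives to primitives, so it takes $\kappa_{S'}(\phi)$ to $\kappa_S(\phi)$. Comparing coefficients gives
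$$f_{n+1}=f_n\qquad\text{and}\qquad\frac{f_{n+1}}n=\frac{f_n}{n-1}.$$
Hence $f_n=0$.
\end{proof}

\subsection{The graph of handlebodies}

Let $\Sigma$ be a closed surface of genus $G$ with the trivial bundle. Define a graph $\cG$ as follows. A vertex is a handlebody $H$ with boundary $\Sigma$ and an extension of the bundle, up to isomorphism relative to $\Sigma$. An oriented edge is a pair $e=(H,H')$ whose union is $\#^{G-1}S^1\times S^2$ with the trivial bundle. The union bounds $X_e=\natural^{G-1}S^1\times B^3$, which is unique by \cite{LP72}. We call $X_e$ the \textbf{sector} of $e$. It is obtained from $H\times I$ by attaching one $2$-handle.

The group $\Gamma=H^1(\Sigma;\Z/2)\rtimes\Mod(\Sigma)$ acts on $\cG$. It is transitive on vertices, and on oriented edges by Waldhausen's theorem \cite{Wal68}. The graph is connected. Indeed, any two handlebodies are joined by a path, because each Lickorish twist takes the standard handlebody to itself or to a neighbor. Crossing an edge and returning allows us to change the bundle by the dual of a core curve, and these duals span $H^2(H,\partial H;\Z/2)$.

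Fix a Lagrangian subspace $L_*\subset H_1(\Sigma;\Q)$, and a $3$-manifold $M$ with boundary $\Sigma$ in which exactly $L_*$ is null-homologous. Let $\sigma(e)$ be the signature of the $2$-handle cobordism from $M\cup H$ to $M\cup H'$. By Wall's theorem \cite{Wal69}, it is, up to a fixed sign, the Maslov index of the three Lagrangians. Changing $L_*$ changes $\sigma$ by a coboundary, so the class $[\sigma]\in H^1(\cG)$ is $\Gamma$-invariant. It is nonzero on the triangle given by the slopes $0,1,\infty$ in one handle.

\begin{lem}\label{lem: cochain}
Suppose $\zeta$ is a function on the oriented edges whose sums over closed paths are $\Gamma$-invariant. Then there are constants $A,B$ and a function $\varphi$ on the vertices such that
$$\zeta(e)=A+B\sigma(e)+\varphi(H')-\varphi(H).$$
\end{lem}

\begin{proof}
By transitivity, the sum of $\zeta$ over an edge and its reverse is a constant $2A$. So $\zeta-A$ is a $1$-cochain with invariant class. It suffices to show that $\dim H^1(\cG)^\Gamma\le1$.

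Suppose a cochain $\eta$ has invariant class. Write $\phi\eta-\eta=\delta u_\phi$ for $\phi\in\Gamma$. The failure of $u$ to be a cocycle is a class in $H^2(\Gamma;\C)$, which is one-dimensional by Harer \cite{Har83}. If this class vanishes, we can take $u$ to be a cocycle with values in the functions on the vertices. By Shapiro's lemma, its class lies in $H^1$ of a vertex stabilizer. This group vanishes, because the handlebody group has finite abelianization \cite{Waj98}. Hence $\eta$ is cohomologous to an invariant cochain. An invariant cochain is zero, since some element of $\Gamma$ reverses each edge.
\end{proof}

\subsection{An invariant primitive}

Let $R$ be an odd torus that meets $\Sigma$ in a disk $D$ containing the basepoint. The orientations on $D$ are opposite, so $R\cup\Sigma$ contains the odd surface $S=R\#\Sigma$. Let $U_R=R\times D^2$. Let $U_\Sigma$, $U_H$ and $U_e$ be $4$-dimensional thickenings of $R\cup\Sigma$, $R\cup H$ and $R\cup X_e$, in which $R$ and $\Sigma$ have trivial normal bundles. These are pieces with free boundary, and
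$$U_R,\ S\times D^2\subset U_\Sigma\subset U_H,\ U_{H'}\subset U_e .$$
By Lemmas \ref{lem: handles} and \ref{lem: Munoz}, the map $\Phi$ identifies
\begin{equation}\label{eq: standard}
H\cF(U_H)=\cA\otimes\Lambda^*H_1(H),\qquad H\cF(U_e)=\cA\otimes\Lambda^*H_1(X_e).
\end{equation}

\begin{conv}
We use the following model, so that the same pieces embed along every path. Near $\Sigma$, a piece is $\Sigma$ times a region in the plane, and $R$ leaves $\Sigma$ along a fixed ray $r_0$. In $U_H$, the handlebody lies along a second ray $r_1$. Fix a diffeomorphism $\theta$ of the plane that is the identity near the origin and near $r_0$, and pushes $r_1$ counterclockwise elsewhere. In $U_e$, the handlebody $H'$ lies along $\theta(r_1)$. Along a path, the $i$-th handlebody lies along $\theta^i(r_1)$. In particular, the handlebodies share a collar of $\Sigma$.
\end{conv}

Fix a primitive $(*,\sa_R,\xi_R)$ on $R$. Fix polynomials $P_k$, homogeneous mod $8$, such that
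$$\tilde\rho(x,\ell+\ell')=\tilde\rho(x,\ell)+\sum_{k=1}^3\ell'_kP_k(x,\ell,\ell').$$
For a fundamental cycle $\sa$ of $\Sigma$, substituting $\ell=\ell\sa_R$ and $\ell'=\ell\sa$ gives cycles $P_k\in\cS(U_\Sigma)$. In a piece containing some $U_H$, the classes $\ell_k[\Sigma]$ vanish. There, modulo $J_1$, equation (\ref{eq: rho}) gives
\begin{equation}\label{eq: P}
[P_1]=1,\qquad[P_2]=-\frac1{32}\cdot\frac x2,\qquad[P_3]=\frac3{1024}.
\end{equation}

\begin{defn}
A \textbf{descent datum} is a tuple $(\sa,P_1,P_2,P_3,\xi)$, where $\sa$ is a fundamental cycle of $\Sigma$, the $P_k\in\cS(U_\Sigma)$ are cycles in the above classes, and $\xi\in\cF(U_\Sigma)$ has degree $1$. We require $d\xi=\Phi\cO(\sa)$, where $\cO$ is the chain map
$$\cO(c)=\sum_{k=1}^3\ell_k(c)P_k .$$
Two data are \textbf{equivalent} if they are related by the following moves.
\begin{enumerate}[(a)]
\item Add a boundary to $\xi$.
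\item For a $3$-chain $c$ in $\Sigma$, add $\partial c$ to $\sa$ and $\Phi\cO(c)$ to $\xi$.
\item For $p\in\cS(U_\Sigma)$, add $dp$ to $P_k$ and $\Phi(\ell_k(\sa)p)$ to $\xi$.
\end{enumerate}
A primitive $(*,\sa_R+\sa,\xi_S)$ on $S$ gives a datum with $\xi=\xi_S-\xi_R$. Such data are called \textbf{standard}.
\end{defn}

Given a datum, choose fundamental chains with $\partial[H]=\sa$ and $\partial[X_e]=[H']-[H]$. Then
$$f_H=\Phi\cO[H]-\xi\in\cF(U_H)$$
is a cycle of degree $1$. Its class is independent of $[H]$, because $H_3(H)=0$. The class is unchanged by moves (a) and (b). Move (c) changes $f_H$ by $-d\Phi(\ell_k[H]p)$, so it also preserves the class.

The automorphisms of $\Sigma$ and its bundle that are the identity near $D$ act on the pieces and on the standard data. They surject onto $\Gamma$.

\begin{prop}\label{prop: invariant}
There is a standard datum whose equivalence class is invariant under these automorphisms. For this datum, $f_H$ is exact for every vertex $H$.
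\end{prop}

\begin{proof}
By Lemma \ref{lem: Munoz} part (1), the difference of two primitives on $S$ is $\Phi(y)$ for some $y\in\bA(S\times D^2)$. Moves (b) and (c) give a polynomial formula for the homology (\ref{eq: homology}). Hence the second datum is equivalent to the first with $\Phi(y)$ added to $\xi$.

On $U_\Sigma$, the map $\Phi$ kills the ideal generated by the relations $J_1$ of $R$. Move (c), with $p$ a cycle, absorbs all multiples of $[\Sigma]$ and $\ell_2[\Sigma]$. So the classes of standard data are permuted transitively by the degree $1$ part of $\cA\otimes\Lambda^*H_1(\Sigma)/(\ell_2[\Sigma])$. Setting $x=2$ identifies this space with
$$\mathbf V=\bigoplus_{k\le G,\ k\equiv3\ (4)}\Lambda_0^kH_1(\Sigma).$$
An element of $\mathbf V$ changes $[f_H]$ by minus its image in (\ref{eq: standard}). Each summand of $\mathbf V$ is irreducible and has nonzero image. So the classes of standard data form an affine space over $\mathbf V$, and a class is determined by the collection of all $[f_H]$. In particular, the action on this affine space factors through $\Gamma$.

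An element $\phi$ that is trivial on $H_1(\Sigma)$ acts by a translation. By Johnson's theorem, the translation lies in $\Lambda^3_0H_1(\Sigma)$. This component is the image of $\kappa_S(\phi)$, which is zero by Lemma \ref{lem: Torelli}. So the action factors through $\mathrm{Sp}(2G,\Z)$. The central element $-1$ acts on $\mathbf V$ by $-1$, so it has a unique fixed point. This point is fixed by the whole group.

For this datum, $[f_H]$ is invariant under the stabilizer of $H$. The stabilizer contains an element acting by $-1$ on $H_1(H)$. Since $[f_H]$ is odd, it vanishes by (\ref{eq: standard}).
\end{proof}

Fix this datum, and choose $g_H$ with $dg_H=f_H$. For an edge $e=(H,H')$, define the cycle
$$z_e=\Phi\cO[X_e]-g_{H'}+g_H\in\cF(U_e).$$
It has degree $0$. Let $\zeta(e)\in\C$ be the coefficient of $1$ in its class, using (\ref{eq: standard}).

\begin{prop}\label{prop: zeta}
The function $\zeta$ satisfies the hypothesis of Lemma \ref{lem: cochain}.
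\end{prop}

\begin{proof}
By Proposition \ref{prop: invariant}, it suffices to show that the sums over closed paths depend only on the equivalence class of the datum. The choice of $[X_e]$ does not matter, because $H_4(X_e)=0$. Changing $g_H$ or $[H]$ changes $\zeta$ by a coboundary. Moves (a) and (b) leave $z_e$ unchanged, after the evident changes of $g_H$ and $[H]$. For move (c), subtract $\Phi(\ell_k[H]p)$ from $g_H$. Then $z_e$ changes by $d\Phi(\ell_k[X_e]p)$.
\end{proof}

\section{The triple cup product}\label{sec: cup}

\begin{proof}[Proof of Theorem \ref{thm: cup}]
Choose a Heegaard splitting $N=Y\# T^3=H\cup_\Sigma H'$ of genus $G\ge5$. The bundle is trivial on $\Sigma$, so $H$ and $H'$ define vertices of $\cG$. Regard $N\times I$ as a piece with two ends. Take $R$ to be an odd torus in the $T^3$ summand, pushed to a different level and joined to $\Sigma$ by a finger. Then $U_H$ and $U_{H'}$ embed in $N\times I$. By Proposition \ref{prop: invariant}, the cycle
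$$f_H-f_{H'}=\Phi\cO[N]$$
is exact. The term $[N]P_1$ is already a boundary in $\cS(N\times I)$, because of the generators at the ends. By (\ref{eq: P}) and Remark \ref{rem: T3}, we conclude that
$$-\frac1{32}\ell_2[Y]+\frac3{1024}\ell_3[Y]$$
acts as zero on $\Is(Y,\lambda)$. Since $\ell_2[Y]=2\sum\psi_iS_i$ and $\ell_3[Y]=6\tau_Y$, this is part (1).

For part (2), let $h\in H_2(Y;\Z)$. For even $m$, the class $[R]+mh$ is represented by a connected odd surface. Given finitely many such $m$, Lemma \ref{lem: Munoz} provides one polynomial $\rho$ such that
$$\rho\big(2,\,m\mu(h),\,m\mu(\ell_2h)\big)=0$$
on $\Is(Y,\lambda)$ for each of them. On $\Is(Y,\lambda;0)$, the operators $\mu(h)$ and $\mu(\ell_2h)$ commute and are nilpotent. So there the left side is a polynomial in $m$ of degree at most $\dim\Is(Y,\lambda;0)$. If we use enough values of $m$, it vanishes identically. Its linear coefficient gives
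$$\mu(h)=\frac1{32}\mu(\ell_2h).$$
By (\ref{eq: tau}), we obtain $\sum\mu(\psi_i)\mu(S_i)=\frac6{32}\mu(\tau_Y)$ on this summand. Comparing with part (1) gives $\mu(\tau_Y)=0$.
\end{proof}

\section{The total cobordism maps}\label{sec: total}

\subsection{Fans}

\begin{defn}
Suppose $Z$ is a piece without free boundary. A \textbf{fan} on $Z$ consists of $3$-manifolds $M,H_0,\dots,H_n\subset Z$ with common boundary $\Sigma$, in this cyclic order, which cut $Z$ into
$$C^-,\ X_{e_1},\ \dots,\ X_{e_n},\ C^+ .$$
Here $e_i=(H_{i-1},H_i)$ is an edge of $\cG$. We require that $R$ and the ends lie in $C^-\cup C^+$, and that $H_1(\Sigma)\to H_1(Z)$ is zero.
\end{defn}

We place $M$ near the ray $r_0$. Let $U_M$ and $U^\pm$ be the pieces that thicken $R\cup M$ and $R\cup C^\pm$.

\begin{lem}\label{lem: fan}
Suppose $V$ is a connected $4$-manifold with a bundle, built from handles of index at most two, and $\partial V=H\cup H'$ is a Heegaard splitting. After sufficiently many stabilizations of the splitting, $V$ is the union of the sectors along a path from $H$ to $H'$.
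\end{lem}

\begin{proof}
There is a splitting of $\partial V$ in which the belt circles of the $2$-handles are part of a system of cores of the second handlebody. This property persists under stabilization. By the Reidemeister-Singer theorem, we may assume it for the given splitting. Removing the $2$-handles one at a time gives a path from $H'$ to a handlebody $H''$, and $H\cup H''$ bounds $\natural^jS^1\times B^3$. This splitting is standard by \cite{Wal68}. So its filling is a union of $G-j$ sectors, by \cite{LP72}.
\end{proof}

Let $A,B$ be the constants given by Proposition \ref{prop: zeta} and Lemma \ref{lem: cochain}.

\begin{prop}\label{prop: sum}
Given a fan, suppose $o_M\in\cS(U_M)$ and $o^\pm\in\cS(U^\pm)$ satisfy
$$do_M=\cO(\sa),\qquad do^-=\cO[H_0]-o_M,\qquad do^+=o_M-\cO[H_n].$$
Suppose also that $\Phi o_M-\xi$ is exact. Then the cycle $o_Z=o^-+\sum_i\cO[X_{e_i}]+o^+$ satisfies
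$$\Phi(o_Z)=\big(A\chi(Z)+B\sigma(Z)\big)\Phi(1)+m^-+m^+\in H\cF(Z).$$
Here $m^\pm\in H\cF(U^\pm)$ depends only on $M$, $C^\pm$ and the choices made on them.
\end{prop}

\begin{proof}
Write $\Phi o_M-\xi=dg_M$. Then $\Phi(o_Z)$ is the sum of the cycles
$$\Phi o^--g_{H_0}+g_M,\qquad z_{e_1},\ \dots,\ z_{e_n},\qquad\Phi o^+-g_M+g_{H_n}.$$
Loops in $X_e$ are null-homologous in $Z$, so the image of $z_e$ is $\zeta(e)\Phi(1)$. The manifold $Z$ is the union of $C^-$, a sequence of $n$ two-handle cobordisms, and $C^+$. Thus
$$\chi(Z)=\chi(C^-)+n+\chi(C^+),\qquad\sigma(Z)=\sigma(C^-)+\sum_i\sigma(e_i)+\sigma(C^+).$$
By Lemma \ref{lem: cochain}, the sum $\sum\zeta(e_i)$ equals $A\chi(Z)+B\sigma(Z)$ plus one constant for each of $C^\pm$. Add these multiples of $\Phi(1)$ to the first and last cycles to obtain $m^\pm$.
\end{proof}

\begin{lem}\label{lem: constants}
If $G$ is large enough, then $A=B=3/32$.
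\end{lem}

\begin{proof}
Fix a large integer $m$, and let $Z$ be one of $E(m)$, $E(m+1)$ and $E(m)\#\cpb$. Let $R$ be a fibre. Take the bundle dual to the sum of a section and a class of square $0$ or $2$ orthogonal to the section and the fibre. For one of these two choices, the moduli spaces have dimension $0$ mod $8$.

These manifolds have simple type. For this bundle, the Donaldson series of $E(m)$ is $\pm e^{Q/2}\cosh^{m-2}(R)$, where $Q$ is the intersection form, and blowing up multiplies the sum of exponentials by the hyperbolic cosine of the exceptional class \cite{FS95,KM95}. In each case, every class in the exponents has square $2\chi+3\sigma$. Inserting $\ell_2[Z]$ applies the Laplacian of $Q$ to the series. Hence
$$\Phi(1)\neq0,\qquad\Phi\Big(\frac x2\,\ell_2[Z]\Big)=(b_2+2\chi+3\sigma)\Phi(1)=(3\chi+3\sigma-2)\Phi(1).$$

Choose $k$ so that each of the three complements of $R$ has a handle decomposition with $k$ three-handles and no four-handles. Let $C^-=(R\times D^2)\natural^kS^1\times B^3$ be the union of a neighborhood of $R$ and these three-handles. For large $G$, Lemma \ref{lem: fan} gives fans on the three manifolds with the same splitting of $\partial C^-$. We take $M$ to be a parallel copy of $H_n$, and $C^+$ to be the product between them.

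Set $o_M=\cO[M]$ and $o^\pm=\cO[C^\pm]$. The cycle $\Phi o_M-\xi$ is exact, because it is homologous to $f_{H_n}$ in $U^+$, and $U_M\to U^+$ induces a quasi-isomorphism. We have $o_Z=\cO[Z]$ and $\ell_3[Z]=0$. By Proposition \ref{prop: foundation} part (2) and (\ref{eq: P}),
$$\Phi(o_Z)=\Big(\frac3{16}(\chi+\sigma)-\frac3{32}(\chi+\sigma)+c\Big)\Phi(1),$$
where $c$ is independent of $Z$. Each $U^\pm$ is $U_R$ with one-handles attached. By Lemmas \ref{lem: handles} and \ref{lem: Munoz}, the images of $m^\pm$ are therefore also fixed multiples of $\Phi(1)$. The three pairs $(\chi,\sigma)$ are affinely independent, so the lemma follows from Proposition \ref{prop: sum}.
\end{proof}

\subsection{The three-torus summand}

Let $T^3_\circ$ be $T^3$ minus a ball, with the bundle used to define $\Is$. Fix a vertex $H_*$ with the trivial bundle. From now on, let $M=H_*\natural T^3_\circ$, where $R\subset T^3_\circ$. For $k=2,3$, choose a cycle $t_k\in\Sym^k\widetilde C(T^3_\circ)$ that represents $\ell_k[T^3]$. Set
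$$o_M=\cO[M]-t_2P_2-t_3P_3 .$$

\begin{lem}\label{lem: T3}
The cycle $\Phi o_M-\xi$ is exact.
\end{lem}

\begin{proof}
Let $\omega$ be its class, and let $T=T^3_\circ\times I$. By Lemma \ref{lem: handles},
$$H\cF(U_M)=H\cF(T)\otimes\Lambda^*H_1(H_*).$$
As for $f_H$, the class $\omega$ depends only on the equivalence class of the datum. So it is invariant under the handlebody group of $H_*$, which acts through $\mathrm{GL}(G,\Z)$. Hence $\omega\in H\cF(T)$.

Choose a vertex $H$ such that $H_*\cup H$ is $T^3$ with a nontrivial bundle. Then $N=M\cup H$ is isomorphic to $\partial T$, together with its bundle. Since $f_H$ is exact, the image of $\omega$ in $H\cF(N\times I)=\mathrm{End}\,I(N)$ is $\Phi(o_M-\cO[H])$. This is $\Phi$ of an odd class. The odd generators of $\bA(N\times I)$ come from $H_1(N)$, and they act as zero by Remark \ref{rem: T3}. So this endomorphism is zero.

Apply the endomorphism to the relative invariant of $T$. By the gluing law, the result is the image of $\omega$ under an embedding of $T$ in $T\cup(N\times I)\cong T$. The image of this embedding is a neighborhood of a parallel copy of $T^3_\circ$, so its complement is a product. Thus $\omega=0$.
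\end{proof}

\subsection{The commutator formula}

In the rest of the paper, cobordisms are between rational homology spheres and have $b_1=0$, and $\nu\in H_2(W;\Z)$. We write $F(W,\nu;s)=\Is(W,\nu;s)$ and $F(W,\nu)=\sum_sF(W,\nu;s)$.

\begin{prop}\label{prop: total}
There are endomorphisms $\sM_Y$ of $\Is(Y)$, for all rational homology spheres $Y$, such that for every $(W,\nu):Y\to Y'$ we have
\begin{equation}\label{eq: total}
\sM_{Y'}F(W,\nu)-F(W,\nu)\sM_Y=\sum_sd(W,s)F(W,\nu;s).
\end{equation}
\end{prop}

\begin{proof}
This is a system of affine equations, each involving finitely many unknowns. Such a system has a solution if every finite subsystem does. So we consider a finite list of cobordisms, and include the product cobordism of each manifold that occurs as an end.

{\bf Step 1}. We construct fans whose outer sectors depend only on the ends. Choose $k$ so that, for every $W$ in the list, the complement of the base path has a handle decomposition with $k$ three-handles and no four-handles. Write $\Sigma=\Sigma_1\#\Sigma_2\#\Sigma_3$, with genera $G_1,G_1,k$, and let $H_*$ be a corresponding boundary connected sum. For each $Y$, fix a handlebody $H_Y^-$ that differs from $H_*$ only along $\Sigma_1$, where the two give a splitting of $Y$. Fix $H^+_Y$ in the same way, using $\Sigma_2$. The splittings $(H_*,H^\pm_Y)$ are the free boundaries of copies of $(Y\times I)\natural^{G_1+k}S^1\times B^3$, which we orient as incoming and outgoing sectors.

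The union along $H_*$ of the incoming sector for $Y$ and the outgoing sector for $Y'$ is
$$(Y\times I)\,\natural\,(Y'\times I)\,\natural^kS^1\times B^3 .$$
We identify it with the union of the collars, a neighborhood of the base path, and the three-handles. The base path crosses $H_*$ once, near the basepoint. For large $G_1$, Lemma \ref{lem: fan} fills the rest of $W$ by a path from $H_Y^-$ to $H^+_{Y'}$. Summing with $T^3\times I$ gives a fan on $Z=W^\#$ in which $M=H_*\natural T^3_\circ$. The sector $C^-$ depends only on $Y$, and $C^+$ depends only on $Y'$. We take $G_1$ large enough for Lemma \ref{lem: constants}. Note that $Z$ and $W$ have the same $\chi$ and $\sigma$.

{\bf Step 2}. We choose $o^\pm$. In $C^-$, the cycle $[M]-[H_0]$ is homologous to the end $Y\# T^3$. Since $Y$ is a rational homology sphere, its image under $\ell_j$ is homologous to $t_j$ for $j=2,3$. So there are chains $\lambda_j^-\in\Sym^j\widetilde C(C^-)$ with
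$$\partial\lambda^-_j=\ell_j[H_0]-\ell_j[M]+t_j .$$
Set $o^-=[C^-]P_1+\lambda_2^-P_2+\lambda_3^-P_3$, where $[C^-]$ includes the generator at the end. Define $o^+$ in the same way. By Lemma \ref{lem: T3}, the hypotheses of Proposition \ref{prop: sum} hold.

{\bf Step 3}. We compute $\Phi(o_Z)$ on $\Is$. We have $o_Z=[Z]P_1+\lambda_2P_2+\lambda_3P_3$, where $\lambda_j$ is a $4$-cycle in $\Sym^j\widetilde C(Z)$. By Remark \ref{rem: T3}, we may discard all monomials with a factor in $H_1(T^3)$ or $H_2(T^3)$. Since $b_1(W)=0$, nothing remains of $\lambda_3$, and $\lambda_2$ lies in $\Sym^2H_2(W)$.

Classes in $H^2(W)$ are represented on $Z$ by cocycles that vanish on $C^-\cup C^+$. Evaluating two such cocycles on $\lambda_2$ gives their cup product on $\sum[X_{e_i}]$. So $\lambda_2$ is dual to the intersection form. We have $b_2(W)=\chi(W)$. Hence Theorem \ref{thm: BS}, Proposition \ref{prop: foundation} part (2) and (\ref{eq: P}) give
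$$\Phi(o_Z)=\sum_s\Big(\frac3{16}(\chi+\sigma)+c-\frac{\chi+s^2}{32}\Big)F(W,\nu;s),$$
where $c$ depends only on $\rho$.

{\bf Step 4}. We compute the other side of Proposition \ref{prop: sum}. By Lemma \ref{lem: handles}, the class $m^-$ is a sum of endomorphisms of $I(Y\# T^3)$, each followed by the one-handle map and the action of a product of loops. The loops are null-homologous in $Z$, so only the term without loops contributes. The same holds for $m^+$. Cobordism maps commute with $\mu(x)$, so we may project these endomorphisms to the $2$-eigenspaces. We obtain endomorphisms $m_Y^\pm$ of $\Is(Y)$, and we absorb $c$ into $m^+_Y$. With $A=B=3/32$, Proposition \ref{prop: sum} becomes
$$-\frac1{32}\sum_s(s^2-2\chi-3\sigma)F(W,\nu;s)=m^+_{Y'}F(W,\nu)+F(W,\nu)m^-_Y .$$
The product cobordism gives $m_Y^-=-m^+_Y$. Thus $\sM_Y=-8m^+_Y$ satisfies (\ref{eq: total}).
\end{proof}

\section{The components of cobordism maps}\label{sec: components}

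Fix operators as in Proposition \ref{prop: total}, and define
$$E(W,\nu;s)=\sM_{Y'}F(W,\nu;s)-F(W,\nu;s)\sM_Y-d(W,s)F(W,\nu;s).$$
We must show that this vanishes. By Theorem \ref{thm: BS} part (4), it suffices to treat $\nu=0$, which we then omit from the notation. Equation (\ref{eq: total}) says that
\begin{equation}\label{eq: sumE}
\sum_sE(W,\nu;s)=0
\end{equation}
for every $\nu$. Since $d$ is additive, the components of a composition satisfy
\begin{equation}\label{eq: Leibniz}
E(W_2\circ W_1)=E(W_2)F(W_1)+F(W_2)E(W_1).
\end{equation}

\subsection{Simply connected cobordisms}

Let $N\ge5$ be odd. Let $D_N:Y\to Y\# L$ be the trace of $(-N)$-surgery on an unknot, where $L$ is the resulting lens space. Write $F_j$ and $E_j$ for the components of $F(D_N)$ and $E(D_N)$ whose class takes the value $j$ on the core sphere.

Suppose $W$ is a cobordism from $Y$, and $W\#n\cpb$ contains an embedded sphere $S$ with
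$$[S]=h+\sum_im_ie_i,\qquad S\cdot S=-N,$$
where $h\in H_2(W;\Z)$ and the $e_i$ are the exceptional spheres. Then $W\#n\cpb=V\circ D_N$ for a cobordism $V$. Suppose $\nu=\sum_{i\in I}e_i$ has even intersection with $S$. The class $\nu'=N\nu+(\nu\cdot S)[S]$ comes from $V$ and agrees with $\nu$ mod $2$. Set
$$p(t)=2^{-n}\prod_{i\in I}(t^{m_i}-t^{-m_i})\prod_{i\notin I}(t^{m_i}+t^{-m_i}).$$
Theorem \ref{thm: BS}, together with (\ref{eq: Leibniz}) and equation (\ref{eq: sumE}) for $V$, gives
\begin{equation}\label{eq: generating}
\begin{aligned}
\sum_jt^jF(V,\nu')F_j&=\pm\,p(t)\sum_st^{s(h)}F(W;s),\\
\sum_jt^jF(V,\nu')E_j&=\pm\,p(t)\sum_st^{s(h)}E(W;s).
\end{aligned}
\end{equation}

For odd $r$, let $\mathcal P_r$ be the space of Laurent polynomials that are invariant under $t\mapsto t^{-1}$ and have odd exponents in $[-r,r]$.

\begin{lem}\label{lem: lens}
We have the following.
\begin{enumerate}[(1)]
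\item The images of the $F_j$ span $\Is(Y\# L)$.
\item For each $q=\sum q_jt^j$ in $\mathcal P_N+(t^2-t^{-2})\mathcal P_{N-4}$, there is a map $V_q:\Is(Y\# L)\to\Is(Y)$ such that $V_qF_j=q_j\cdot\mathrm{Id}$ and $V_qE_j=0$ for all $j$.
\end{enumerate}
\end{lem}

\begin{proof}
Take $W=Y\times I$, for which $E=0$. First let $[S]=e_1+\dots+e_N$. The nonzero components of $V\circ D_N$ are indexed by sign vectors, and each is $2^{-N}\mathrm{Id}$. Different sign vectors have different restrictions to $V$, except for the two constant vectors. Composing with the components of $V$ therefore shows that the $F_j$, for the $N$ odd values $-N<j\le N$, are injective and have independent images. The K\"unneth formula \cite{Sca15} gives $\dim\Is(Y\# L)=N\dim\Is(Y)$. This proves part (1).

For the same sphere, the polynomials $p$ are multiples of $(t-t^{-1})^{2i}(t+t^{-1})^{N-2i}$, and these span $\mathcal P_N$. Next take $[S]=2e_0+e_1+\dots+e_{N-4}$, with $0\in I$. These polynomials span $(t^2-t^{-2})\mathcal P_{N-4}$. By (\ref{eq: generating}), linear combinations of the maps $F(V,\nu')$ give part (2).
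\end{proof}

\begin{prop}\label{prop: simply connected}
If $W$ is simply connected, then $E(W;s)=0$ for all $s$.
\end{prop}

\begin{proof}
Choose $h\in2H_2(W;\Z)$ on which the finitely many classes $s$ with $F(W;s)\ne0$ take distinct values. Represent $h$ by an immersed sphere, and blow up its double points. This gives an embedded sphere with multiplicities $m_i\in\{0,\pm2\}$. Tube it to a line in one more copy of $\cpb$, and to conics in many more copies. Then $N=\sum m_i^2-h\cdot h$ is odd. With enough conics, we have
$$|s(h)|+\sum_i|m_i|\le N-2$$
for all these $s$. Let $I$ consist of the index of one conic.

Now $p$ is $(t^2-t^{-2})$ times a symmetric polynomial with odd exponents, and each $s(h)$ is even. Splitting $t^{s(h)}$ into its symmetric and antisymmetric parts shows that $t^{s(h)}p$ lies in $\mathcal P_N+(t^2-t^{-2})\mathcal P_{N-4}$. By (\ref{eq: generating}) and Lemma \ref{lem: lens},
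$$F(V,\nu')=\pm\sum_sF(W;s)\,V_{t^{s(h)}p},$$
since the two sides agree on the image of every $F_j$. Hence $F(V,\nu')E_j=0$ for all $j$. The second line of (\ref{eq: generating}) gives $\sum_st^{s(h)}E(W;s)=0$, and the exponents are distinct.
\end{proof}

\subsection{The general case}

\begin{lem}\label{lem: injective}
For every rational homology sphere $Y$, there is a simply connected cobordism $W'$ from $Y$ to a rational homology sphere such that $F(W')$ is injective.
\end{lem}

\begin{proof}
We attach $2$-handles successively along knots that generate $\pi_1(Y)$. So it suffices to show that, for a framed knot $K$ in a rational homology sphere $Y$, the map $\Is(Y)\to\Is(Y_n(K))$ is injective for $n\ll0$.

Use Floer's exact triangle \cite[Theorem 2.1]{Sca15}, with the twisted bundle placed on $Y_{n+1}(K)$. The kernel of our map is the image of the map of the $2$-handle cobordism $Y_{n+1}(K)\to Y$. Let $p$ be the order of $K$, and let $S_0$ be a connected rational Seifert surface. In the boundary of the $2$-handle, $\partial S_0$ is a $(p,q)$ torus link, and $|q|\to\infty$ as $n\to-\infty$. Cap it off by the fibre surface of that link. This gives a closed surface $S$ with
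$$S\cdot S=p|q|,\qquad-\chi(S)=p|q|-p-|q|-\chi(S_0).$$
For $n\ll0$, the map vanishes by Theorem \ref{thm: BS} part (1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: grading}]
First suppose that $W:Y\to Y'$ consists of $2$-handles. Take $W'$ from Lemma \ref{lem: injective}, starting at $Y'$. The map $\pi_1(Y')\to\pi_1(W)$ is onto, so $W'\circ W$ is also simply connected. Proposition \ref{prop: simply connected} and (\ref{eq: Leibniz}) give $F(W';s')E(W;s)=0$ for all $s'$ and $s$. Summing over $s'$ and using injectivity, we obtain $E(W;s)=0$.

For general $W$, choose a handle decomposition with handles of index $1$, $2$ and $3$. Since $b_1(W)=0$, some of the $2$-handles cancel the $1$-handles in rational homology. Together they form a cobordism $W_1$ from $Y$ to a rational homology sphere, with $b_1=b_2=0$. Turning the remainder upside down and repeating the argument, we write
$$W=W_3\circ W_2\circ W_1,$$
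where $W_2$ consists of $2$-handles and $b_1(W_3)=b_2(W_3)=0$. The maps of $W_1$ and $W_3$ have only one component, so $E$ vanishes for them by (\ref{eq: sumE}). Hence $E(W;s)=0$ by (\ref{eq: Leibniz}).

Subtract a common scalar from the operators so that $\sM_{S^3}=0$. The vanishing of $E$ means that $F(W,\nu;s)$ sends the generalized $z$-eigenspace of $\sM_Y$ to the generalized $(z+d(W,s))$-eigenspace of $\sM_{Y'}$. Choose a $\Q$-linear map $\pi:\C\to\Q$ with $\pi(1)=1$. Let $\Is_r(Y)$ be the sum of the generalized eigenspaces with $\pi(z)=r$. Since every $d(W,s)$ is rational, these gradings have both of the required properties.
\end{proof}

\begin{thebibliography}{KM11b}

\bibitem[BS23]{BS23}
J.~A. Baldwin and S.~Sivek. Instantons and L-space surgeries. {\em J. Eur. Math. Soc.}, 25(10):4033--4122, 2023.

\bibitem[Don02]{Don02}
S.~K. Donaldson. {\em Floer homology groups in Yang-Mills theory}. Cambridge Tracts in Mathematics 147, Cambridge University Press, 2002.

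\bibitem[FS92]{FS92}
R.~Fintushel and R.~J. Stern. Integer graded instanton homology groups for homology three-spheres. {\em Topology}, 31:589--604, 1992.

\bibitem[FS95]{FS95}
R.~Fintushel and R.~J. Stern. Donaldson invariants of 4-manifolds with simple type. {\em J. Differential Geom.}, 42:577--633, 1995.

\bibitem[GK16]{GK16}
D.~Gay and R.~Kirby. Trisecting 4-manifolds. {\em Geom. Topol.}, 20:3097--3132, 2016.

\bibitem[Har83]{Har83}
J.~Harer. The second homology group of the mapping class group of an orientable surface. {\em Invent. Math.}, 72:221--239, 1983.

\bibitem[IK21]{IK21}
G.~Islambouli and M.~Klug. Representing smooth 4-manifolds as loops in the pants complex. {\em Math. Res. Lett.}, 28, 2021.

\bibitem[Joh80]{Joh80}
D.~Johnson. An abelian quotient of the mapping class group $\mathcal I_g$. {\em Math. Ann.}, 249:225--242, 1980.

\bibitem[Joh85]{Joh85}
D.~Johnson. The structure of the Torelli group III: the abelianization of $\mathcal I$. {\em Topology}, 24:127--144, 1985.

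\bibitem[KM95]{KM95}
P.~B. Kronheimer and T.~S. Mrowka. Embedded surfaces and the structure of Donaldson's polynomial invariants. {\em J. Differential Geom.}, 41:573--734, 1995.

\bibitem[KM10]{KM10}
P.~B. Kronheimer and T.~S. Mrowka. Knots, sutures, and excision. {\em J. Differential Geom.}, 84:301--364, 2010.

\bibitem[KM11a]{KM11a}
P.~B. Kronheimer and T.~S. Mrowka. Khovanov homology is an unknot-detector. {\em Publ. Math. Inst. Hautes \'Etudes Sci.}, 113:97--208, 2011.

\bibitem[KM11b]{KM11b}
P.~B. Kronheimer and T.~S. Mrowka. Knot homology groups from instantons. {\em J. Topol.}, 4:835--918, 2011.

\bibitem[LP72]{LP72}
F.~Laudenbach and V.~Po\'enaru. A note on 4-dimensional handlebodies. {\em Bull. Soc. Math. France}, 100:337--344, 1972.

\bibitem[LY22a]{LY22a}
Z.~Li and F.~Ye. Knot surgery formulae for instanton Floer homology I: the main theorem. arXiv:2206.10077, 2022.

\bibitem[LY22b]{LY22b}
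Z.~Li and F.~Ye. Knot surgery formulae for instanton Floer homology II: applications. arXiv:2209.11018, 2022.

\bibitem[MW97]{MW97}
G.~Moore and E.~Witten. Integration over the $u$-plane in Donaldson theory. {\em Adv. Theor. Math. Phys.}, 1:298--387, 1997.

\bibitem[Mu\~n99]{Mun99}
V.~Mu\~noz. Ring structure of the Floer cohomology of $\Sigma\times S^1$. {\em Topology}, 38:517--528, 1999.

\bibitem[OS06]{OS06}
P.~Ozsv\'ath and Z.~Szab\'o. Holomorphic triangles and invariants for smooth four-manifolds. {\em Adv. Math.}, 202:326--400, 2006.

\bibitem[Sca15]{Sca15}
C.~Scaduto. Instantons and odd Khovanov homology. {\em J. Topol.}, 8:744--810, 2015.

\bibitem[Thu74]{Thu74}
W.~Thurston. Foliations and groups of diffeomorphisms. {\em Bull. Amer. Math. Soc.}, 80:304--307, 1974.

\bibitem[TY26]{TY26}
L.~Tang and F.~Ye. Eigendecomposition for instantons via $\infty$-category. arXiv:2611.30364, 2026.

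\bibitem[Waj98]{Waj98}
B.~Wajnryb. Mapping class group of a handlebody. {\em Fund. Math.}, 158:195--228, 1998.

\bibitem[Wal68]{Wal68}
F.~Waldhausen. Heegaard-Zerlegungen der 3-Sph\"are. {\em Topology}, 7:195--203, 1968.

\bibitem[Wal69]{Wal69}
C.~T.~C. Wall. Non-additivity of the signature. {\em Invent. Math.}, 7:269--274, 1969.

\bibitem[Wit88]{Wit88}
E.~Witten. Topological quantum field theory. {\em Comm. Math. Phys.}, 117:353--386, 1988.

\end{thebibliography}

\end{document}
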